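\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{pb}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Ric}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\df}{def}
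\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\area}{area}

\title{On the length spaces which are initial values of Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which compact length spaces $X$ arise as the Gromov--Hausdorff limit, as $t\searrow0$, of a smooth Ricci flow on a given closed manifold $M^n$, $n\geq3$. If $X$ is locally Lipschitz connected, we show that the only obstruction is topological: such a flow exists if and only if some continuous map $M\to X$ is surjective on fundamental groups. No assumption is made on the curvature or the dimension of $X$. In particular, every simply connected closed Riemannian manifold, and the Hilbert cube, is the initial value of a Ricci flow on $\Sp^3$. If $X$ is given by a Finsler metric on $M$, the flow can be chosen with $t|\Rm|\to0$. The Lipschitz condition cannot be dropped: there is a length metric on $\T^3$, Reifenberg flat with vanishing constant, which is not the initial value of any Ricci flow on $\T^3$.
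\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq 3$. A compact length space $X$ is called the \emph{initial value} of a smooth Ricci flow $(M,g(t))_{t\in(0,T]}$ if $(M,d_{g(t)})\to X$ in the Gromov--Hausdorff sense as $t\searrow0$. Our subject is the existence problem for this notion.

\begin{pb}\label{problem}
Which compact length spaces are initial values of Ricci flows on $M$?
\end{pb}

If $|\Rm|\leq c/t$ and $\Rc\geq-1$ along the flow, then the initial value is homeomorphic to $M$, see \cite[Lemma 3.1]{ST}. If it is moreover a smooth Riemannian manifold, then the flow is smooth up to time zero, see \cite{DSS}. For a general flow, one would like to know whether the equation imposes any restriction on the dimension, the topology or the infinitesimal structure of $X$. In the other direction, one would like to know whether it suffices that $X$ be close to $\R^n$ at all small scales, as is the case for hypersurfaces moving by mean curvature \cite{Her}.

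We solve Problem \ref{problem} within the following class of spaces.

\begin{defn}\label{LC}
A compact length space $X$ is \emph{locally Lipschitz connected} (up to dimension $n$) if for every $\ep>0$ there is a $\delta>0$ such that, for $2\leq k\leq n$, every $\delta$-Lipschitz map $\partial[0,1]^k\to X$ extends to an $\ep$-Lipschitz map $[0,1]^k\to X$.
\end{defn}

\noindent\textbf{Examples.} The condition is invariant under bi-Lipschitz homeomorphisms. By coning off, one sees that it holds for closed Riemannian and Finsler manifolds of any dimension, for finite connected polyhedra, for compact locally $\mathrm{CAT}(\kappa)$ length spaces, and for compact convex subsets of Banach spaces.

\subsection{Main results}

\begin{thm}\label{main}
Let $X$ be a locally Lipschitz connected compact length space. The following are equivalent.
\begin{enumerate}
\item[(i)] $X$ is the initial value of a Ricci flow on $M$.
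\item[(ii)] $X$ is the Gromov--Hausdorff limit of some sequence of Riemannian metrics on $M$.
\item[(iii)] There is a continuous map $M\to X$ which is surjective on $\pi_1$.
\end{enumerate}
Furthermore, let $(M,g_0(t))_{t\in[0,T]}$ be a smooth Ricci flow, and suppose that some map $(M,g_0(0))\to X$ with Lipschitz constant less than $1$ is surjective on $\pi_1$. Then $g_0(t)$ is a limit in $C^\infty_{loc}(M\times(0,T])$ of Ricci flows with initial value $X$.
\end{thm}

For simply connected $X$ we may use a constant map, and obtain the following.

\begin{cor}
Let $X$ be a simply connected closed Riemannian manifold of any dimension, or a compact convex subset of a Banach space. Then every smooth Ricci flow on $M\times[0,T]$ is a limit in $C^\infty_{loc}(M\times(0,T])$ of Ricci flows with initial value $X$.
\end{cor}

These flows cannot satisfy $|\Rm|\leq c/t$ in general. Indeed, this bound gives $g(t)\leq (T/t)^{C}g(T)$ and, by Hamilton's distance estimate \cite[Section 17]{HamFor}, $d_{g(s)}\leq d_{g(t)}+C\sqrt t$ for $s<t$. It therefore forces $X$ to have finite Minkowski dimension. The next theorem shows that an even stronger bound does not force $X$ to be infinitesimally Euclidean.

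\begin{thm}\label{finsler}
Let $\Phi$ be a continuous reversible Finsler metric on $M$. Then $(M,d_\Phi)$ is the initial value of a Ricci flow on $M$ with
\[
t\max_M|\Rm(g(t))|\to0\quad\text{and}\quad t^{-1/2}\inj(g(t))\to\infty\qquad\text{as }t\searrow0 .
\]
Every smooth Ricci flow $(M,g_0(t))_{t\in[0,T]}$ with $g_0(0)>\Phi^2$ is a limit of such flows in $C^\infty_{loc}(M\times(0,T])$.
\end{thm}

Outside the class of Definition \ref{LC}, the equation does impose a restriction. We call $X$ \emph{Reifenberg flat with vanishing constant}, of dimension $n$, if $r^{-1}d_{GH}(B(x,r),\B^n_r)\to0$ uniformly in $x\in X$ as $r\to0$.

\begin{thm}\label{obstruction}
There is a length space $X$, homeomorphic to $\T^3$ and Reifenberg flat with vanishing constant, which is a Gromov--Hausdorff limit of Riemannian metrics on $\T^3$, but is not the initial value of any Ricci flow on $\T^3$.
\end{thm}

No curvature bound on the flow is assumed in Theorem \ref{obstruction}.

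\subsection{Related results}
Ricci flows have been started from metrics which are continuous, or $L^\infty$-close to a smooth metric, by Simon \cite{Sim02} and Koch--Lamm \cite{KL}. Non-collapsed limit spaces with lower curvature bounds are treated in \cite{Sim12,ST,BCW}, spaces with positively curved conical singularities in \cite{GS}, and singular surfaces in \cite{Ric,FR}. For recent uniqueness results see Flower \cite{Flo} and Flower--Lee--Schulze \cite{FLS}. These works concern $n$-dimensional spaces which satisfy a curvature condition or are close to a prescribed model. Our theorems require neither. The price is that the flows we construct are far from unique.

The static counterpart of Theorem \ref{main} goes back to Ferry and Okun \cite{FO}, who realised quotients of $M$ with connected fibres, including infinite-dimensional ones, as limits of Riemannian metrics on $M$. What is new in Theorem \ref{main} is that the approximating metrics can be taken to be the time slices of a single Ricci flow.

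The closest earlier result on Ricci flow is due to Topping \cite{Top}. He constructed a \emph{sequence} of flows on $\T^2$ whose initial metrics contain thin shortcuts, which are lost in the limit; see \cite{LNN} for thin shortcuts with almost non-negative scalar curvature. Lemma \ref{thin} below is based on this phenomenon. The fact that a long thin cigar attached to a surface disappears in a short time was exploited by Giesen and Topping \cite{GT}, and it underlies Section \ref{fins}. We indicate the origin of the individual estimates where they are used.

\subsection{Outline of paper}
The flows are built backwards in time. Given a smooth metric $g$, we look for metrics which are closer to $X$, and whose Ricci flow returns almost to $g$ almost at once. We use two modifications with this property.

In Section \ref{deturck} we show, using an $L^2$ estimate for the Ricci--DeTurck flow, that $g$ may be changed at will near a compact set of measure zero. This allows us to shorten curves. In Section \ref{fins} we show that one may attach a \emph{fin} $\Sigma\times[0,L]$, of any height $L$, along a flat torus $\Sigma$ of codimension two. This is the main analytic step, since the fin is collapsed and its curvature is much larger than the inverse of its lifetime.

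In Section \ref{lifting} we map a fin onto a given homotopy in $X$, and so lift geodesics of $X$ to $M$. Finitely many such moves improve a Gromov--Hausdorff approximation, without the intermediate time slices moving far from $X$. Theorems \ref{main} and \ref{finsler} are proved in Section \ref{proofs}. Section \ref{tori} is independent of the others, and contains the proof of Theorem \ref{obstruction}.

\subsection{An open problem}
We do not solve Problem \ref{problem} for spaces which fail to be locally Lipschitz connected. The obstruction in Section \ref{tori} is specific to low dimensions, and we leave the following open.

\begin{pb}
Is every Reifenberg flat length metric on a closed smooth manifold of dimension $n\geq4$ the initial value of a Ricci flow?
\end{pb}

\subsection{Notation}
\begin{enumerate}
\item $\cM$ is the space of smooth Riemannian metrics on $M$, with the $C^\infty$ topology.
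\item For $\cT\subseteq\cM$ and $\eta>0$, $\cT^\eta$ is the set of $h\in\cM$ such that $e^{-\eta}g<\varphi^*h<e^\eta g$ for some $g\in\cT$ and some diffeomorphism $\varphi$. It is open, and invariant under diffeomorphisms.
\item $\cK(g):=\max_M|\Rm(g)|+\inj(g)^{-2}$. This function is continuous on $\cM$, see \cite{Ehr}.
\item $\B^k_r$ is the open ball of radius $r$ about $0$ in $\R^k$, and $\B_r:=\B_r^2$.
\item Paths are parametrised on $[0,1]$, geodesics have constant speed and are minimising, and homotopies of paths fix the endpoints.
\end{enumerate}

\section{Ricci--DeTurck flow and modifications on thin sets}\label{deturck}

\subsection{Attainable metrics}
We first fix the language in which the backwards construction is carried out.

\begin{defn}\label{attain}
Let $g\in\cM$, $\cS,\cT\subseteq\cM$ and $\eta>0$. We say that $g$ is \emph{$\eta$-attainable from $\cS$ along $\cT$} if, for every neighbourhood $\cN$ of $g$ and every $\tau>0$, there is a smooth Ricci flow $(M,h(t))_{t\in[0,s]}$ with $0<s<\tau$ such that
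\[
h(0)\text{ is isometric to an element of }\cS,\qquad h(t)\in\cT^\eta\text{ for all }t,\qquad h(s)\in\cN .
\]
We add the word \emph{gently} if one can also arrange $t\,\cK(h(t))<\eta$ for all $t$. We omit $\eta$ if the property holds for every $\eta>0$.
\end{defn}

These notions are compatible with scaling and with diffeomorphisms. The next two lemmas use only that a Ricci flow on a closed manifold depends continuously on its smooth initial metric.

\begin{lemma}\label{trans}
Suppose that $g$ is $\eta$-attainable from $\cS$ along $\cT$, and that every element of $\cS$ is $\eta$-attainable from $\cS'$ along $\cT$. Then $g$ is $\eta$-attainable from $\cS'$ along $\cT$. The same holds for gentle attainability.
\end{lemma}

\begin{proof}
Given $\cN$ and $\tau$, take a flow $(h(t))_{t\in[0,s]}$ as in Definition \ref{attain}. There is a flow $(h'(t))_{t\in[0,s']}$ in $\cT^\eta$, starting from a metric isometric to an element of $\cS'$, with $s'$ as small and $h'(s')$ as close to $h(0)$ as we wish. It then extends to $[0,s'+s]$, and $h'(s'+t)$ is uniformly close to $h(t)$. The conditions $s'+s<\tau$, $h'(s'+t)\in\cT^\eta$, $h'(s'+s)\in\cN$ and $(s'+t)\cK(h'(s'+t))<\eta$ are open, so the claim follows.
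\end{proof}

\begin{lemma}\label{limit}
Let $(M,g_0(t))_{t\in[0,T]}$ be a smooth Ricci flow and $\cS_0=\{g_0(0)\}$. Suppose that, for each $j\geq0$, every element of $\cS_j$ is attainable from $\cS_{j+1}$ along $\cT_j$, and that
\[
\sup_{g\in\cT_j}d_{GH}\big((M,d_g),X\big)\to0\qquad\text{as }j\to\infty .
\]
Then $g_0(t)$ is a limit in $C^\infty_{loc}(M\times(0,T])$ of Ricci flows $g(t)$ with initial value $X$. If attainability is gentle for every $j$, we can arrange that $t\,\cK(g(t))\to0$ as $t\searrow0$.
\end{lemma}

\begin{proof}
Put $\eta_j=1/(j+1)$, $S_0=0$ and $h_0=g_0$. Suppose that $h_j$ is a Ricci flow on $[-S_j,T]$, with $h_j(-S_j)$ isometric to an element of $\cS_j$. By assumption there is a Ricci flow $h_{j+1}$ on an interval $[-S_{j+1},T]$, with $h_{j+1}(-S_{j+1})$ isometric to an element of $\cS_{j+1}$, such that
\begin{equation}\label{open}
h_{j+1}(t)\in\cT_j^{\eta_j}\qquad\text{for }t\in[-S_{j+1},-S_j].
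\end{equation}
In the gentle case we also have $(t+S_{j+1})\cK(h_{j+1}(t))<\eta_j$ on this interval. We can make $S_{j+1}-S_j>0$ arbitrarily small, and $h_{j+1}$ arbitrarily close to $h_j$ in $C^\infty(M\times[-S_j,T])$.

Let these tolerances decrease sufficiently fast. Then $S_j\nearrow S$, with $S$ as small as we wish, and $h_j$ converges in $C^\infty_{loc}(M\times(-S,T])$ to a Ricci flow $h$, which is as close to $g_0$ on $[0,T]$ as we wish. As the conditions above are open, $h$ still satisfies \eqref{open} for every $j$, and in the gentle case $(t+S)\cK(h(t))<\eta_j$ on $[-S_{j+1},-S_j]$. The metrics in $\cT_j$ have uniformly bounded diameter for large $j$, so those in $\cT_j^{\eta_j}$ also converge to $X$. Hence $g(t):=h(t-S)$ has the required properties.
\end{proof}

\subsection{Small perturbations}
Let $\tilde g$ be a background metric, possibly depending on time, with connection $\nabla$ and curvature $\tilde R$. The Ricci--DeTurck flow is the equation, see \cite[Lemma 2.1]{Shi},
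\begin{equation}\label{RDT}
\partial_tG_{ij}=G^{ab}\nabla_a\nabla_bG_{ij}-G^{ab}\tilde g^{pq}\big(G_{ip}\tilde R_{jaqb}+G_{jp}\tilde R_{iaqb}\big)+G^{-1}*G^{-1}*\nabla G*\nabla G .
\end{equation}
A smooth solution becomes a Ricci flow when pulled back by a suitable family of diffeomorphisms, and this family may be taken to be the identity at any one prescribed time.

We use the following result of Simon \cite{Sim02}. Let $\tilde g$ be independent of time, with $|\Rm(\tilde g)|\leq1$, and let $|G(0)-\tilde g|\leq\delta\leq\delta_0(n)$. Then the solution exists up to a time $T(n,\delta)>0$, and satisfies
\begin{equation}\label{simon}
|G(t)-\tilde g|\leq C(n)\delta,\qquad |\nabla^kG(t)|\leq C_kt^{-k/2}.
\end{equation}
Here $C_k$ depends only on $n$, $k$ and bounds for finitely many derivatives of $\Rm(\tilde g)$.

\begin{lemma}\label{small}
For every $\eta>0$ there is a $\delta=\delta(n,\eta)>0$ with the following property. Let $g,g_i\in\cM$ satisfy $|g_i-g|_g\leq\delta$ and $g_i\to g$ in $L^2$. Let $\cN$ be a neighbourhood of $g$, and $\tau>0$. Then for all large $i$ there is a Ricci flow $(h(t))_{t\in[0,s]}$, $0<s<\tau$, with $h(0)$ isometric to $g_i$ and
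\[
h(t)\in\{g\}^\eta,\qquad t\,\cK(h(t))<\eta,\qquad h(s)\in\cN .
\]
\end{lemma}

\begin{proof}
After scaling we may assume that $\inj(g)\geq1$, and that \eqref{simon} holds for $\tilde g=g$ with $C_1,C_2,C_3$ depending only on $n$. Let $G_i$ and $G$ be the solutions of \eqref{RDT} starting from $g_i$ and $g$.

Interpolating in \eqref{simon} on balls of radius $\sqrt t$ gives $|\nabla G_i|^2+|\nabla^2G_i|\leq C(n)\delta^{1/3}/t$. Thus $|\Rm(G_i(t))|\leq C(n)\delta^{1/3}/t$ for $t\leq\delta^{1/3}$. Since $G_i(t)$ is uniformly equivalent to $g$, its balls of radius $r\leq1$ have volume at least $c(n)r^n$. The injectivity radius estimate of \cite{CGT} now gives $t\,\cK(G_i(t))\leq C(n)\delta^{1/3}$ for such $t$. The first two requirements therefore hold if $\delta$ is small.

For the third we use an $L^2$ estimate, as in \cite{SSS} and \cite[Lemma 6.1]{DSS}. The difference $w=G_i-G$ satisfies
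\[
\big|\partial_tw-G_i^{ab}\nabla_a\nabla_bw\big|\leq C(n)|\nabla w|^2+C'(|\nabla w|+|w|),
\]
where $C'$ depends on the smooth solution $G$ but not on $i$. Integrating by parts with respect to $g$, and using $|w|\leq C(n)\delta$, we find
\[
\frac d{dt}\int_M|w|^2\leq-\big(1-C(n)\delta\big)\int_M|\nabla w|^2+C'\int_M\big(|w||\nabla w|+|w|^2\big)\leq C''\int_M|w|^2 .
\]
Hence $G_i(t)\to G(t)$ in $L^2$, and by \eqref{simon} smoothly for each $t>0$. Fix a small $s<\tau$ such that $G(s)$ lies in the interior of $\cN$, and let $h$ be the Ricci flow associated to $G_i$ with $h(s)=G_i(s)$.
\end{proof}

\subsection{Large perturbations on thin sets}

\begin{lemma}\label{thin}
Let $g\in\cM$, let $A\subset M$ be a compact set of measure zero, $O\supset A$ an open set, and $\hat g$ a smooth metric defined near $\overline O$. For $\chi\in C^\infty_c(O,[0,1])$ put $g_\chi=(1-\chi)g+\chi\hat g$. Then $g$ is gently attainable from $\{g_\chi:\chi=1\text{ near }A\}$, along the set of all $g_\chi$.
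\end{lemma}

\begin{proof}
Fix $\eta>0$, and choose $m\in\mathbb N$ such that $|\hat g-g|_{g_\chi}\leq m\,\delta(n,\eta)$ on $O$ for every $\chi$. Let
\[
\cS_k=\{g_\chi:\ \chi\leq k/m\text{ on }M,\ \ \chi=k/m\text{ near }A\},\qquad 0\leq k\leq m .
\]
Choose $\chi_i\in C_c^\infty(O,[0,1])$, equal to $1$ near $A$, whose supports have volume tending to zero. If $g_\chi\in\cS_k$ and $k<m$, then the metrics $g_{\chi+\chi_i/m}\in\cS_{k+1}$ are $\delta$-close to $g_\chi$ and converge to it in $L^2$. By Lemma \ref{small}, $g_\chi$ is gently $\eta$-attainable from $\cS_{k+1}$ along $\{g_\chi\}$. Since $\cS_0=\{g\}$, the claim follows from Lemma \ref{trans}.
\end{proof}

\section{Fins which the Ricci flow removes in a short time}\label{fins}

Suppose that $(M,g)$ contains an open set isometric to $(\B_r\times\Sigma,|dz|^2+g_\Sigma)$, where $(\Sigma,g_\Sigma)$ is a flat torus of dimension $n-2$. A \emph{profile} is a smooth radial function $u\geq1$ on $\B_r$ such that $u-1$ has compact support. Let $g[u]$ be the metric which equals $u|dz|^2+g_\Sigma$ on $\B_r\times\Sigma$ and $g$ elsewhere. We define the \emph{height} of $u$ by
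\[
\hgt(u)=\int_0^r\big(\sqrt{u(\rho)}-1\big)\,d\rho .
\]

\begin{thm}\label{finthm}
For every $L>0$, the metric $g$ is attainable from $\{g[u]:L<\hgt(u)<2L\}$ along $\{g[u]:\hgt(u)<2L\}$.
\end{thm}

The point is that $L$ is not restricted in terms of $r$. For the proof we scale so that $r=4$, and put $H=3L/2$.

\subsection{The two-dimensional model}
Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For small $a>0$ let
\[
b=ae^{-H/a},\qquad u_0(z)=1+\chi(|z|)\frac{a^2}{b^2+|z|^2}.
\]
This describes a plane with a cigar of radius $a$ attached. Let $u$ be the bounded solution of $\partial_tu=\Delta_{\R^2}\log u$ on $\R^2\times[0,\infty)$ with $u\geq1$ and $u(\cdot,0)=u_0$. For fixed $a$ this problem is uniformly parabolic. The solution is smooth with bounded derivatives, satisfies $u\leq1+a^2/b^2$, and is radial and non-increasing in $|z|$.

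The metrics $u|dz|^2$ form a Ricci flow. We denote its scalar curvature by $R$, so that $\partial_tu=-Ru$. In this section constants are independent of $a$, and $o(1)$ refers to $a\to0$.

\begin{lemma}\label{model}
For small $a$ and $0\leq t\leq\sqrt a$ the following hold.
\begin{enumerate}
\item[(i)] $|\nabla^kR|\leq Ca^{-2-k}$ for $k\leq2$, and $R\geq-1/(t+2t_0)$, where $t_0=ca^2$.
\item[(ii)] $\hgt(u_0)=H+o(1)$, and $\int_0^4(\sqrt{u(\rho,t)}-1)\,d\rho\leq H+o(1)$.
\item[(iii)] $\sup u(\cdot,\sqrt a)=1+o(1)$.
\item[(iv)] On $\{2\leq|z|\leq4\}$, the function $u-1$ and each of its derivatives in space and time is $O(a^N)$ for every $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On the regions $\{|z|\leq b\}$, $\{b\leq|z|\leq a\}$ and $\{|z|\geq a\}$ we use the coordinates $w=z/b$, $w=\log z$ and $w=z/a$. The conformal factor of $a^{-2}u_0|dz|^2$ is then, respectively,
\[
\frac{b^2}{a^2}+\frac1{1+|w|^2},\qquad \frac{|z|^2}{a^2}+\frac{|z|^2}{b^2+|z|^2},\qquad 1+\frac{\chi(a|w|)}{b^2/a^2+|w|^2}.
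\]
These functions lie in $[\frac12,2]$, and their $w$-derivatives are bounded uniformly in $a$. Hence at $t=0$ we have $|\nabla^kR|\leq C_ka^{-2-k}$, and $f=-\log u$ satisfies $|\nabla f|\leq C/a$.

We now argue as in \cite{HamSurf}. Along the flow $\partial_tf=\Delta f=R$, so that
\[
(\partial_t-\Delta)\big(R+|\nabla f|^2\big)=R^2-2|\nabla^2f|^2\leq0 .
\]
Thus $R\leq Ca^{-2}$ at all times. Choose $c$ such that $R\geq-1/(2t_0)$ at $t=0$. The lower bound then follows from $(\partial_t-\Delta)R=R^2$. The derivative bounds follow from the maximum principle for $t\leq a^2$, and from Shi's estimates \cite{Shi} for $t\geq a^2$.

(ii) The first claim holds because $\int_0^aa(b^2+\rho^2)^{-1/2}d\rho=H+O(a)$ and $\int_a^\infty(u_0-1)\,d\rho\leq a$. For the second, let $\mu(\rho,t)=\int_0^\rho(u(\sigma,t)-1)\,\sigma\,d\sigma$. Then
\begin{equation}\label{mu}
\partial_t\mu=\rho\,\partial_\rho\log u\leq0,
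\end{equation}
and therefore $0\leq\mu\leq m:=\frac{a^2}2\log(1+b^{-2})=aH(1+o(1))$. Using $\sqrt u-1\leq\sqrt{u-1}$ and the Cauchy--Schwarz inequality, we get
\[
\int_0^4(\sqrt u-1)\,d\rho\leq a+\int_b^4\sqrt{u-1}\,d\rho\leq a+\sqrt{m\log(4/b)}=H+o(1).
\]

(iii) We give a direct argument for radial solutions; general estimates of this kind are proved in \cite{TY}. Since $u$ is non-increasing in $\rho$,
\begin{equation}\label{tail}
u(\rho,t)\leq1+2m/\rho^2 .
\end{equation}
Let $s=\sqrt a/3$ and $\rho_0=\sqrt s$, so that $m/s\to0$. Integrating \eqref{mu} gives, for $0\leq\rho\leq\rho_0$,
\begin{equation}\label{avg}
\frac1s\int_t^{t+s}\log u(\rho,\tau)\,d\tau\leq\log\Big(1+\frac{2m}s\Big)+\frac1s\int_\rho^{\rho_0}\mu(\sigma,t)\,\frac{d\sigma}\sigma .
\end{equation}
By (i) we have $\partial_tu\leq u/t$, so $u(\cdot,2s)\leq2u(\cdot,\tau)$ for $\tau\in[s,2s]$. Taking $t=s$ in \eqref{avg} and using $\mu\leq m\leq s$, we obtain $u(\rho,2s)\leq6\rho_0/\rho$. Hence $\mu(\sigma,2s)\leq\min\{m,6\rho_0\sigma\}\leq\sqrt{6m\rho_0\sigma}$ for $\sigma\leq\rho_0$.

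Now take $t=2s$ and $\rho=0$ in \eqref{avg}. As $u(0,t)=\sup u(\cdot,t)$ is non-increasing in $t$,
\[
\log u(0,3s)\leq 2m/s+2\sqrt{6m/s}=o(1).
\]

(iv) On $\{|z|\geq1\}$ we have $u_0=1$, and $1\leq u\leq2$ by \eqref{tail}. Local estimates for uniformly parabolic equations \cite{LSU} bound all derivatives of $u$ on $\{2\leq|z|\leq4\}\times[0,1]$, independently of $a$. On this set, $u-1$ and all its derivatives vanish at $t=0$. They are therefore $O(t^N)$ for every $N$.
\end{proof}

\subsection{Stability of the model}
The error made in gluing the model into $M$ is smaller than any power of $a$. We show that it is amplified by at most a fixed power of $a$. As in \cite{AC}, the barrier is built from the scalar curvature.

\begin{proof}[Proof of Theorem \ref{finthm}]
Let $g(t)$ be the Ricci flow starting from $g$. Since $g$ is flat on $\B_4\times\Sigma$, the tensor $g(t)-g$ vanishes there to infinite order at $t=0$. Fix a radial cut-off function $\zeta\in C_c^\infty(\B_3,[0,1])$ with $\zeta=1$ on $\B_2$, and define
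\[
\tilde g(t)=\zeta\,\big(u(t)|dz|^2+g_\Sigma\big)+(1-\zeta)\,g(t),\qquad 0\leq t\leq\sqrt a .
\]
Then $\tilde g(0)=g[u_0]$. By Lemma \ref{model}(iv), the error $E=\partial_t\tilde g+2\Rc(\tilde g)$ is $O(a^N)$ for every $N$. The curvature of $\tilde g$ is bounded by $Ca^{-2}$ everywhere, and by $C$ outside $\B_2\times\Sigma$. Norms and derivatives now refer to $\tilde g(t)$.

Let $G=\tilde g+h$ be the solution of \eqref{RDT} with $h(0)=0$. By the derivative estimates of \cite{Shi,Sim02}, it can be continued as long as $|h|$ stays below a small dimensional constant. Put $P=\partial_t-G^{ij}\nabla_i\nabla_j$ and $(\mathring Rh)_{ij}=\tilde R_{ikjl}h^{kl}$. Expanding \eqref{RDT} gives
\[
Ph=2\mathring Rh-\Rc\circ h-h\circ\Rc-E+O\big(|\nabla h|^2+a^{-2}|h|^2\big).
\]
On $\B_2\times\Sigma$ we have $2\langle\mathring Rh,h\rangle=2R\det h'$, where $h'$ is the $2\times2$ block of $h$ tangent to the disc, written in an orthonormal frame. Consequently
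\[
2\langle\mathring Rh,h\rangle\leq q|h|^2,\qquad\text{where }q=|R|\text{ on }\B_2\times\Sigma,\text{ and }q=C\text{ elsewhere.}
\]
In the evolution of $|h|^2$, the Ricci terms cancel against those coming from $\partial_t\tilde g$. Thus
\[
P|h|^2\leq-2G^{ij}\langle\nabla_ih,\nabla_jh\rangle+2q|h|^2+C|h|\big(|\nabla h|^2+a^{-2}|h|^2+|E|\big).
\]
Where $h\neq0$, Kato's inequality gives $P|h|\leq q|h|+C(|\nabla h|^2+a^{-2}|h|^2+|E|)$. For a large constant $\Lambda$, the function $V=|h|+\Lambda|h|^2$ therefore satisfies
\begin{equation}\label{PV}
PV\leq q|h|+C\big(a^{-2}|h|^2+|E|\big)\qquad\text{wherever }0<|h|\leq c .
\end{equation}

We compare $V$ with
\[
B=a^5(t+t_0)^3\,W,\qquad W=1+(t+t_0)\,\zeta R .
\]
By Lemma \ref{model} we have $t_0\leq W\leq Ca^{-2}$, and
\begin{equation}\label{Bbounds}
ca^{13}\leq B\leq Ca^3,\qquad|\nabla^2B|\leq Ca .
\end{equation}
On $\B_2\times\Sigma$ we have $(\partial_t-\Delta)W=RW$ and $|R|\leq R+2/(t+t_0)$. Hence
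\begin{equation}\label{Bsuper}
(\partial_t-\Delta)B\geq(q+1)B .
\end{equation}
Elsewhere $W-1$ and its derivatives are $o(1)$, while $3/(t+t_0)\geq a^{-1/2}$. So \eqref{Bsuper} holds on all of $M$ for small $a$.

Suppose that $V=B$ at some first time and some point. There $0<|h|\leq B$, and \eqref{PV}--\eqref{Bsuper} give
\[
0\leq P(V-B)\leq-B+Ca^{-2}B^2+C|E|+CB|\nabla^2B|\leq(-1+Ca)B .
\]
This is impossible for small $a$. Hence $G$ exists on $[0,\sqrt a]$, and $|h|\leq Ca^3$.

It follows that $G(t)$ is $(1+o(1))$-bi-Lipschitz to $g[1+\zeta(u(t)-1)]$, uniformly in $t$. By Lemma \ref{model}(ii) these profiles have height less than $2L$, and $\hgt(u_0)>L$. By Lemma \ref{model}(iii), $G(\sqrt a)\to g$ uniformly as $a\to0$. Lemma \ref{small} now shows that the associated Ricci flow can be continued within $\{g\}^\eta$, for an arbitrarily short time, so that up to a diffeomorphism it ends in any given neighbourhood of $g=g[1]$.
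\end{proof}

\section{Lifting geodesics and improving Gromov--Hausdorff approximations}\label{lifting}

In this section $X$ is a locally Lipschitz connected compact length space.

\subsection{Preliminaries}
We record three standard consequences of Definition \ref{LC}.

\begin{lemma}\label{top}
\begin{enumerate}
\item[(i)] There is a non-decreasing function $\omega:(0,\infty)\to(0,\infty]$, with $\omega(\ell)\geq\ell$ and $\omega(\ell)\to0$ as $\ell\to0$, with the following property. If $\omega(\ell)<\infty$, then any two $\ell$-Lipschitz paths in $X$ with the same endpoints are joined by an $\omega(\ell)$-Lipschitz homotopy.
\item[(ii)] There is a $\delta_1>0$ such that paths with the same endpoints, at uniform distance less than $\delta_1$, are homotopic. Homotopic Lipschitz paths are joined by a Lipschitz homotopy.
\item[(iii)] For every $\ep>0$ there is a $\delta>0$ with the following property. Any map from the vertices of a smooth triangulation of $M$ to $X$, which sends adjacent vertices to points at distance less than $\delta$, extends to a Lipschitz map $M\to X$ sending each simplex to a set of diameter less than $\ep$.
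\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the case $k=2$ of Definition \ref{LC}. For (iii), map the edges to geodesics and extend over one skeleton at a time.

For (ii), consider first a continuous loop $\Sp^1\to X$ of small diameter. Divide the open disc into triangles by the sides of the inscribed regular $2^k$-gons, map these chords to geodesics, and fill in each triangle using Definition \ref{LC}. The perimeters of the image triangles tend to zero, so the fillings can be chosen with diameters tending to zero. This gives a continuous extension, so the loop is contractible. The first claim follows by cutting a pair of nearby paths into small quadrilaterals.

Given a continuous homotopy between Lipschitz paths, subdivide the square by a fine grid, replace the interior edges by geodesics, and fill in the small squares using Definition \ref{LC}. The result is Lipschitz.
\end{proof}

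A \emph{pair} $(g,F)$ consists of a metric $g\in\cM$ and a map $F:(M,g)\to X$ which has Lipschitz constant less than $1$ and is surjective on $\pi_1$. Its \emph{defect} is
\[
\df(g,F)=\max\Big\{\sup_{x,y\in M}\big(d_g(x,y)-d_X(Fx,Fy)\big),\ \sup_{p\in X}d_X(p,F(M))\Big\}.
\]
For $\sigma\in(0,\infty]$, let $\cD(\sigma)$ be the set of metrics which belong to some pair of defect less than $\sigma$. Such metrics have Gromov--Hausdorff distance at most $2\sigma$ from $X$.

We estimate defects by the following consequence of the triangle inequality. Suppose that $Q\subseteq M$ is $D$-dense, that $F(Q)$ is $\sigma$-dense, and that $d_g(x,y)\leq d_X(Fx,Fy)+\sigma$ for $x,y\in Q$. Then
\begin{equation}\label{defest}
\df(g,F)\leq\sigma+4D .
\end{equation}

\subsection{Lifting one path}

\begin{prop}\label{move}
Let $(g,F)$ be a pair, $Z\subset M$ a finite set, and $\alpha$ a Lipschitz path from $x\in Z$ to $y\in Z$. Let $\Gamma:[0,1]^2\to X$ be a Lipschitz homotopy from $\Gamma(\cdot,0)=F\circ\alpha$ to a path $\Gamma(\cdot,1)=\beta$, such that every track $\Gamma(\theta,\cdot)$ is $L$-Lipschitz. Let $0<\eta<L$.

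Then $g$ is attainable along $\cD(\df(g,F)+40L)$ from the set of metrics $g'$ for which there are a pair $(g',F')$ and an open set $N\subset M\setminus Z$ such that:
\begin{enumerate}
\item[(a)] $F'=F$ on $M\setminus N$, and $d_{g'}\leq d_g+\eta$ for pairs of points of $M\setminus N$;
\item[(b)] every point of $N$ has $g'$-distance at most $\len_g(\alpha)+10L$ from $x$;
\item[(c)] $d_{g'}(x,y)\leq\Lip(\beta)+\eta$, and $F'(N)$ contains the image of $\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $0<\kappa<\min\{\eta/20,\inj(g)\}$.

\smallskip\noindent\emph{Step 1: a torus along $\alpha$.}
Since $n\geq3$, we can approximate $\alpha$ uniformly by a smooth embedded arc $\tilde\alpha$ in $M\setminus Z$. Choose coordinates on a thin neighbourhood of $\tilde\alpha$ in which it is the segment $[0,1]\times\{0\}$. In this neighbourhood there is an embedded torus $\Sigma\cong\T^{n-2}$ with trivial normal bundle which contains $\tilde\alpha$. To see this, start with a closed planar curve containing the segment, and then repeatedly pass to a translate of the boundary of a thin tube in one more dimension.

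Let $\theta:\Sigma\to[0,1]$ be a smooth non-decreasing function of the first coordinate, uniformly close to that coordinate, with $\theta=0$ near $\tilde\alpha(0)$ and $\theta=1$ near $\tilde\alpha(1)$. We can arrange that
\[
d_g\big(\xi,\alpha(\theta(\xi))\big)<\kappa\qquad\text{for all }\xi\in\Sigma .
\]
Using an orthonormal normal frame and the exponential map, we identify the tube of radius $r<\kappa$ around $\Sigma$ with $N=\B_r\times\Sigma$. For small $r$ it misses $Z$, and
\begin{equation}\label{avoid}
\text{any }v,v'\in M\setminus N\text{ are joined in }M\setminus N\text{ by a path of length at most }d_g(v,v')+\kappa .
\end{equation}
Indeed, fix $r_0\ll\kappa$ and a finite $r_0/2$-dense subset of $\{d_g(\cdot,\Sigma)\geq r_0\}$. As $\Sigma$ has codimension two, we can join these points by almost minimising paths which miss $\Sigma$, and hence miss $N$ for small $r$. Any point of $M\setminus N$ reaches the finite set by moving radially outwards and then along a short geodesic.

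Let $c:M\to M$ be the identity outside $N$. On $N$, let it map $\B_{r_1}\times\{\xi\}$ to $(0,\xi)$, and stretch the radial interval $[r_1,r]$ linearly onto $[0,r]$. Then $\Lip(c)\to1$ as $r\to0$ and $r_1/r\to0$. We may thus assume that $F_1=F\circ c$ has Lipschitz constant less than $1$. Note that $F_1(z,\xi)=F(\xi)$ for $|z|\leq r_1$.

\smallskip\noindent\emph{Step 2: a flat product neighbourhood.}
Define a Lipschitz map $\bar\Gamma:\Sigma\times[0,\infty)\to X$ as follows. On $[0,4\kappa]$, the curve $\bar\Gamma(\xi,\cdot)$ is the image under $F$ of the geodesic from $\xi$ to $\alpha(\theta(\xi))$. For $s\geq4\kappa$,
\[
\bar\Gamma(\xi,s)=\Gamma\Big(\theta(\xi),\min\Big\{1,\frac{s-4\kappa}{4L}\Big\}\Big).
\]
This map is $\frac14$-Lipschitz in $s$. Choose a flat metric $g_\Sigma$ so large that it is also $\frac14$-Lipschitz in $\xi$.

Apply Lemma \ref{thin} with $A=\Sigma$, $O=\B_{r_1/2}\times\Sigma$ and $\hat g=|dz|^2+g_\Sigma$. It shows that $g$ is attainable from metrics $g_1$ which equal $\hat g$ near $\Sigma$. On $O$, the map $F_1$ multiplies the speed of curves by at most a fixed factor less than $1$, for both $g$ and $\hat g$. The same is then true for their convex combinations. So $F_1$ has Lipschitz constant less than $1$ for every $g_\chi$.

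\smallskip\noindent\emph{Step 3: the fin.}
Let $L'=4L+5\kappa$. By Theorem \ref{finthm}, each $g_1$ is attainable from metrics $g_2=g_1[u]$ with $L'<\hgt(u)<2L'$. The intermediate metrics in that theorem dominate $g_1$, so $F_1$ has Lipschitz constant less than $1$ for them.

Extend $u$ by $1$, and let $\lambda(z)=\int_{|z|}^r(\sqrt u-1)\,d\rho$. This function is $1$-Lipschitz for $u|dz|^2$. Define
\[
F_2(z,\xi)=\bar\Gamma(\xi,\lambda(z))\quad\text{on }\B_{r_1}\times\Sigma,\qquad F_2=F_1\quad\text{elsewhere.}
\]
On the product neighbourhood used for the fin, $F_2$ is locally $\frac12$-Lipschitz for $g_2$. Off the support of $\lambda$ it agrees with $F_1$. Hence its Lipschitz constant is less than $1$.

\smallskip\noindent\emph{Step 4: the shortcut.}
We have $F_2=\beta\circ\theta$ on the open subset
\[
\Omega=\{\lambda>4L+4\kappa\}\cup\{\lambda>4\kappa,\ \xi\in\operatorname{int}\theta^{-1}(\{0,1\})\}
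\]
of $N$. Choose $z_1$ with $\lambda(z_1)=5\kappa$. Let $\gamma\subset\Omega$ be the path which runs radially from $(z_1,\tilde\alpha(0))$ to $\Sigma$, then along $\tilde\alpha$, and then radially to $(z_1,\tilde\alpha(1))$. Along $\gamma$, the function $\theta$ increases monotonically from $0$ to $1$.

Apply Lemma \ref{thin} to $g_2$, with $A=\gamma$, $O\Subset\Omega$ and
\[
\hat g=(\Lip(\beta)+\kappa)^2\,d\theta^2+\kappa_1^2\,g_2,
\]
where $0<\kappa_1\leq1$ and $\kappa_1\len_{g_2}(\gamma)\leq\kappa$. It shows that $g_2$ is attainable from metrics $g'$ with $\len_{g'}(\gamma)\leq\Lip(\beta)+2\kappa$. As in Step 2, $F'=F_2$ has Lipschitz constant less than $1$ for $g'$ and for all intermediate metrics.

\smallskip\noindent\emph{Step 5: conclusion.}
The maps $F_1$ and $F_2$ are homotopic to $F$. So every metric which occurs in Steps 2--4 belongs to a pair, and this pair agrees with $(g,F)$ outside $N$. In each of these metrics the radial segments of $N$ have length at most $r+2L'\leq9L$; for Step 4, note that $d\theta$ vanishes on them. By \eqref{avoid}, and \eqref{defest} with $Q=M\setminus N$, all these pairs have defect at most $\df(g,F)+\kappa+36L$. Lemma \ref{trans} gives the claimed attainability.

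Property (a) follows from \eqref{avoid}. So does (b), since every point of $\partial N$ has $g$-distance at most $2\kappa$ from $\alpha$. The endpoints of $\gamma$ are joined radially to $\partial N$ by segments of length at most $6\kappa$. They therefore have $g'$-distance at most $9\kappa$ from $x$ and $y$ respectively, and $d_{g'}(x,y)\leq\Lip(\beta)+20\kappa$. Finally, $F'=\beta\circ\theta$ on $\Sigma$. This proves (c).
\end{proof}

\subsection{Reducing the defect}
Each application of Proposition \ref{move} creates new points, whose distances to the old ones must be corrected in turn. The next proof orders the moves so that this process ends.

\begin{prop}\label{improve}
For all $\ep,\sigma>0$, every element of $\cD(\ep)$ is attainable from $\cD(\sigma)$ along $\cD(100\,\omega(25\ep))$.
\end{prop}

\begin{proof}
Let $(g,F)$ be a pair of defect less than $\ep$, and write $\omega_0=\omega(25\ep)$. Choose $0<\eta\leq\ep/2$ with $50\,\omega(10\eta)<\sigma$. Let $P_0\subset X$ be finite and $\eta$-dense. Join each two points of $P_0$ by a geodesic, subdivide it into segments of length at most $\eta$, and let $P\supseteq P_0$ be the resulting finite set.

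For $p\in P$ choose $o_p\in M$ with $d_X(F(o_p),p)<\ep$. The points $o_p$ are $3\ep$-dense in $(M,g)$, and their images are $2\ep$-dense in $X$.

We apply Proposition \ref{move} finitely many times, and combine the moves by Lemma \ref{trans}. We write $d$ and $F$ for the current distance and map. At each move, $Z$ consists of all points of $M$ named so far. The error parameters of the moves are chosen to have sum less than $\kappa=\eta/|P|$. Thus the image of a named point never changes, and the distance between two points which lie in none of the later sets $N$ increases by less than $\kappa$ in total.

\smallskip\noindent\emph{Step 1: lifting the points of $P$.}
For each $p\in P$, let $\alpha$ be the constant path at $o_p$. Let $\beta$ run along a geodesic from $F(o_p)$ to $p$ and back, and let $\Gamma$ be the homotopy along this geodesic, so that we can take $L=\ep$. The move produces a point $x_p$ with $F(x_p)=p$ and $d(x_p,o_p)\leq10\ep$.

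\smallskip\noindent\emph{Step 2: lifting the segments.}
For each $p,q\in P$ with $d_X(p,q)\leq\eta$, let $\beta$ be a geodesic from $p$ to $q$. We have
\[
d(x_p,x_q)\leq23\ep+\eta+3\kappa\leq25\ep .
\]
If $\omega_0<\infty$, let $\alpha$ be a geodesic from $x_p$ to $x_q$, and use the homotopy of Lemma \ref{top}(i), with $L=\omega_0$. If $\omega_0=\infty$, we use that $F$ is surjective on $\pi_1$ to choose a Lipschitz path $\alpha$ from $x_p$ to $x_q$ with $F\circ\alpha$ homotopic to $\beta$, and we take any Lipschitz homotopy, see Lemma \ref{top}(ii).

From then on $d(x_p,x_q)\leq d_X(p,q)+\kappa$. Summing along the chosen geodesics, we obtain at all later stages
\begin{equation}\label{net}
d(x_p,x_q)\leq d_X(p,q)+\eta\qquad\text{for all }p,q\in P_0 .
\end{equation}

\smallskip\noindent\emph{Step 3: joining the remaining points to the lifts.}
Fix $p_0\in P_0$, and choose a finite set $\{y_0,\dots,y_m\}\subset M$ which is $\eta$-dense for the current metric, with $y_0=x_{p_0}$. Since $M$ is connected, we can order it so that each $y_k$, $k\geq1$, has distance at most $2\eta$ from some $y_j$ with $j<k$. For $k\geq1$ choose $p_k\in P_0$ with $d_X(F(y_k),p_k)\leq\eta$.

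We arrange inductively that $d(y_k,x_{p_k})\leq2\eta$. Suppose that this holds for all indices less than $k$, and let $j$ be as above. Then $d_X(p_j,p_k)\leq4\eta$, so \eqref{net} gives
\[
d(y_k,x_{p_k})\leq d(y_k,y_j)+d(y_j,x_{p_j})+d(x_{p_j},x_{p_k})\leq3\eta+2\eta+5\eta=10\eta .
\]
Apply Proposition \ref{move} to geodesics $\alpha$ from $y_k$ to $x_{p_k}$ and $\beta$ from $F(y_k)$ to $p_k$, with $L=\omega(10\eta)$. From then on $d(y_k,x_{p_k})\leq\eta+\kappa\leq2\eta$, as required.

Consider a point $v\in M$ at the end of this step. If $v$ lies in none of the sets $N$ of Step 3, then it is within $2\eta$ of some $y_k$. Otherwise we apply (b) to the last such set which contains $v$, and find that it is within $11\eta+10\,\omega(10\eta)$ of some $y_k$. In either case $v$ is within $12\,\omega(10\eta)$ of some $x_p$ with $p\in P_0$. By \eqref{net} and \eqref{defest}, the final pair has defect at most $\eta+48\,\omega(10\eta)<\sigma$.

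\smallskip\noindent\emph{Step 4: the intermediate metrics.}
There is nothing to prove if $\omega_0=\infty$. Otherwise all moves have $L\leq\omega_0$ and $\len(\alpha)\leq25\ep$. Considering again the last set $N$, if any, which contains a given point, we see that after every move the points $o_p$ are $13\,\omega_0$-dense. They also satisfy $d(o_p,o_q)\leq d_X(F(o_p),F(o_q))+2\ep$. By \eqref{defest}, the defect after every move is at most $53\,\omega_0$. Hence all moves take place along $\cD(100\,\omega_0)$.
\end{proof}

\section{Ricci flows with a prescribed initial value}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the last assertion. By assumption, $g_0(0)$ belongs to a pair. Put $\cT_0=\cM$, and for $j\geq1$ let
\[
\cS_j=\cD(1/j),\qquad\cT_j=\cD\big(100\,\omega(25/j)\big).
\]
By Proposition \ref{improve}, these sets satisfy the hypotheses of Lemma \ref{limit}. This proves the assertion.

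Assume (iii). Apply Lemma \ref{top}(iii) to the restriction of the given map to the vertices of a fine triangulation. We obtain a Lipschitz map $F:M\to X$ which is uniformly close to the given one, and is therefore surjective on $\pi_1$ by Lemma \ref{top}(ii). For a sufficiently large metric $g_0(0)$, its Lipschitz constant is less than $1$. So (i) follows from what we have just proved. Clearly (i) implies (ii).

Assume (ii), and let $\varphi:(M,d_g)\to X$ be a $\delta$-isometry with $\delta$ small. Use Lemma \ref{top}(iii) to extend its restriction to the vertices of a fine triangulation to a continuous map $F$, uniformly close to $\varphi$. Given a loop in $X$ based at the image of a vertex, choose closely spaced points on it, and join approximate preimages of these points by geodesics. The image under $F$ of the resulting loop is uniformly close to the given loop, and hence homotopic to it. This proves (iii).
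\end{proof}

For a Finsler metric on $M$ there is no need to lift geodesics, so that Lemma \ref{thin} is the only modification required.

\begin{proof}[Proof of Theorem \ref{finsler}]
Let $\cE(\sigma)$ be the set of $g\in\cM$ with $g>\Phi^2$ and $d_g<d_\Phi+\sigma$. By Lemma \ref{limit}, it suffices to show that for all $\ep,\sigma>0$, every $g\in\cE(\ep)$ is gently attainable from $\cE(\sigma)$ along $\cE(\ep)$. Fix $0<\kappa<\sigma/10$ with $d_g+\kappa<d_\Phi+\ep$.

Since $n\geq3$, we can find finitely many disjoint smooth embedded arcs $\gamma_i$ with two properties. First, each pair of points of $M$ is within $g$-distance $\kappa$ of the pair of endpoints of some $\gamma_i$. Second, $\len_\Phi(\gamma_i)<d_\Phi(\gamma_i(0),\gamma_i(1))+\kappa$.

There is a metric $\hat g>\Phi^2$ with $|\gamma_i'|_{\hat g}<\Phi(\gamma_i')+\kappa$ along each arc. Indeed, at a single point these conditions are open and convex, and they are met by an inner product which is large enough on a complement of $\gamma_i'$. So we can use a partition of unity.

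Let $A=\bigcup_i\gamma_i$. All convex combinations of $g$ and $\hat g$ are bounded by $Cg$, for a fixed $C$. Choose a sufficiently fine finite net in $M\setminus A$, join its points by almost minimising paths for $g$ which miss $A$, and let $O$ be a neighbourhood of $A$ which misses these paths. Then all the metrics $g_\chi$ of Lemma \ref{thin} satisfy $d_{g_\chi}\leq d_g+\kappa$, and so lie in $\cE(\ep)$. If $\chi=1$ near $A$, then travelling along a suitable arc $\gamma_i$ gives $d_{g_\chi}\leq d_\Phi+8\kappa$. Thus $g_\chi\in\cE(\sigma)$, and Lemma \ref{thin} completes the proof.
\end{proof}

\section{Least area tori and an obstruction in dimension three}\label{tori}

The evolution of least areas under Ricci flow was studied by Hamilton \cite{HamNS}. We need a bound from below, which comes from the second variation formula, as in the work of Marques and Neves \cite{MN}.

\begin{lemma}\label{area}
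Let $(\T^3,g(t))_{t\in(0,T]}$ be a Ricci flow, and let $A(t)$ be the infimum of the $g(t)$-areas of smooth maps $\T^2\to\T^3$ homotopic to a given coordinate torus. Then $A$ is non-decreasing.
\end{lemma}

\begin{proof}
The function $A$ is locally Lipschitz. Let $t$ be a time at which it is differentiable. By Schoen--Yau \cite{SY}, the infimum at time $t$ is attained by a minimal immersion of a torus $S$. It is stable and two-sided. Let $\nu$ be its unit normal, $\mathrm{II}$ its second fundamental form and $K_S$ its Gauss curvature.

The $g(s)$-area of $S$ is at least $A(s)$, with equality at $s=t$. Hence, by the Gauss equation,
\[
A'(t)=-\int_S\big(R-\Rc(\nu,\nu)\big)=-2\int_SK_S-\int_S\big(|\mathrm{II}|^2+\Rc(\nu,\nu)\big).
\]
The first integral on the right vanishes by the Gauss--Bonnet theorem. The second is non-positive, by the stability inequality applied to a constant function. Thus $A'(t)\geq0$.
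\end{proof}

\begin{lemma}\label{surface}
There are smooth metrics $k_1\leq k_2\leq\cdots$ on $\T^2$, with $\area(k_j)\to\infty$, whose distance functions converge uniformly to a length metric $d$ which induces the usual topology. The space $Y=(\T^2,d)$ is Reifenberg flat with vanishing constant.
\end{lemma}

\begin{proof}
Let $k_1$ be flat and $r_0=1$. Given $k_j$, with distance $d_j$, choose $r_j\leq r_{j-1}/2$ such that its exponential maps are $(1+1/j)$-bi-Lipschitz on balls of radius $r_j$. Put $\eta_j=2^{-j}r_j$, choose a finite $\eta_j$-dense set, and join each two of its points by a geodesic. Let $\chi_j:\T^2\to[0,1]$ be a smooth function which vanishes on these geodesics, and equals $1$ on at least half of the $k_j$-area. We set $k_{j+1}=(1+\chi_j/j)\,k_j$.

Then $\area(k_{j+1})\geq(1+\frac1{2j})\area(k_j)$, so the areas diverge. Also $d_j\leq d_{j+1}\leq d_j+5\eta_j$. Hence $d_j$ converges uniformly to a continuous length metric $d\geq d_1$. For $r_{j+1}\leq r\leq r_j$ we have
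\[
d_j\leq d\leq d_{j+1}+5\cdot2^{-j}r_{j+1}\leq(1+1/j)\,d_j+5\cdot2^{-j}r .
\]
So every ball of radius $r$ in $Y$ is within Gromov--Hausdorff distance $Cr/j$ of $\B_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $X=Y\times\Sp^1$, with the product metric. It is Reifenberg flat with vanishing constant, and is the limit of the Riemannian products $(\T^2,k_j)\times\Sp^1$. Suppose that it is the initial value of a Ricci flow $(\T^3,g(t))_{t\in(0,T]}$. By Lemma \ref{area} there is a constant $A_0$ such that, for every $t$, each of the three coordinate tori is homotopic to a map of $g(t)$-area at most $A_0$.

Fix $j$, and embed $(\T^2,k_j)$ isometrically in $\R^{17}$, using Nash's theorem \cite{Nash}. Given $\delta>0$, choose $t$ so small that there is a $\delta$-isometry $(\T^3,g(t))\to X$. Let $\psi$ be its composition with the $1$-Lipschitz projection $X\to(\T^2,k_j)$.

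On a maximal $\delta$-separated set, $\psi$ is $2$-Lipschitz. Extending each coordinate function from this set, we get a $2\sqrt{17}$-Lipschitz map to $\R^{17}$, at distance $O(\delta)$ from $\psi$. For small $\delta$, the nearest point projection turns it into a $20$-Lipschitz map
\[
f:(\T^3,g(t))\to(\T^2,k_j).
\]
Every loop in $X$ can be lifted approximately to $\T^3$, as in the proof of Theorem \ref{main}. Hence, for small $\delta$, the map $f$ is surjective on $\pi_1$. A map between tori with this property is also surjective on $H_2$. So $f$ has non-zero degree on one of the coordinate tori, and
\[
\area(k_j)\leq400A_0 .
\]
As $j$ was arbitrary, this contradicts Lemma \ref{surface}.
\end{proof}

\end{document}
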